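\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\tO}{\widetilde O}
\newcommand{\bc}{\mathbf c}
\newcommand{\bx}{\mathbf x}
\newcommand{\calP}{\mathcal P}
\newcommand{\load}{\operatorname{load}}
\newcommand{\sk}{\operatorname{sk}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\inn}{\operatorname{in}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\con}{\operatorname{cong}}

\title{Fault-Tolerant Flow Labels and\\ Low-Recourse Tree Flow Sparsifiers}
\author{Claude}
\date{Autonomous unpublished manuscript}

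\begin{document}
\maketitle

\begin{abstract}
We show that max flow in an undirected capacitated graph can be approximated, after any number of edge failures, from labels of polylogarithmic length. Given only the labels of $s$, $t$, and $f$ failed edges, we compute an $O(\log n\log\log n)$-approximation of the surviving $s$-$t$ max flow value in $\tO(f)$ time. Labels of this kind were known for connectivity. For flows, we know of no earlier data structure, even a centralized one, with both polylogarithmic approximation and this query time.

We also consider updates that arrive one at a time. In an unweighted graph undergoing edge insertions and deletions, we deterministically maintain a single tree flow sparsifier of quality $O(\log^4n)$ while making $O(\log^3n)$ amortized changes to the tree per update. The dynamic expander hierarchy has subpolynomial bounds on both quantities. Our update time is polynomial, and making it polylogarithmic remains open.
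\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

In the all-pairs max flow problem, we preprocess a capacitated graph so that the max flow value between any two vertices can be reported quickly. For a fixed undirected graph, the problem is well understood. One Gomory--Hu tree stores all the values~\cite{GH61}, and it can be split into vertex labels of $O(\log^2n)$ bits so that two labels determine the answer~\cite{KKKP04}. If a polylogarithmic loss is allowed, then one tree captures every cut and every multicommodity flow~\cite{Rac02,BKR03,HHR03}. Such a tree is called a \emph{tree flow sparsifier}.

Much less is known once the graph changes. Ideally, each changed edge would cost a polylogarithmic amount, and the approximation would remain polylogarithmic. Existing results miss this goal in both standard models of change:
\begin{enumerate}
\item In the \emph{fault-tolerant} model, a query comes with a set of $f$ failed edges. Dory and Parter~\cite{DP21} decide connectivity from $O(\log^3n)$-bit labels for any $f$, and later work covers deterministic labels, vertex failures, and distances~\cite{LPS25,Lon26}. For flows, there are exact centralized oracles in unweighted graphs when a single edge fails~\cite{BP22} or the flow value is small~\cite{JS21}; see also the open problems in~\cite{LS22}. The general case can be handled by feeding the failures to a dynamic algorithm. This gives either subpolynomial approximation and time per failure~\cite{GRST21,BCK24}, or polylogarithmic approximation with polynomial time per failure~\cite{CGHPS20,GHKMZ26}. Neither option produces labels.
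\item In the \emph{fully dynamic} model, updates arrive indefinitely. The expander hierarchy of Goranci, R\"acke, Saranurak, and Tan~\cite{GRST21} maintains a tree flow sparsifier of an unweighted graph. Both its quality and its \emph{recourse}, the number of changes to the tree per update, are $n^{o(1)}$, because each level multiplies the losses of the level below. To our knowledge, it was open whether both can be polylogarithmic, even with unlimited computation.
\end{enumerate}

We obtain one result in each model:
\begin{enumerate}
\item We reach the goal in full for edge failures. The label length and the approximation are independent of $f$, and the query time is near-linear in $f$.
\item We show that quality and recourse can be polylogarithmic at the same time. The algorithm is a local search, analyzed by one potential function that spans all levels of the tree.
\end{enumerate}

\begin{theorem}[Informal version of Theorem~\ref{thm:labels}]
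The vertices and edges of an undirected graph with polynomially bounded integer capacities can be given labels of $O(\log^{10}n)$ bits with the following property. From the labels of $s$, $t$, and any set $F$ of edges, we can compute in $\tO(|F|+1)$ time a value that, with high probability, is an $O(\log n\log\log n)$-approximation of the $s$-$t$ max flow in $G-F$.
\end{theorem}

\begin{theorem}[Informal version of Theorem~\ref{thm:dynamic}]
A deterministic polynomial-time algorithm maintains a tree flow sparsifier of a fully dynamic unweighted graph with quality $O(\log^4n)$, depth $O(\log n)$, and amortized recourse $O(\log^3n)$.
\end{theorem}

Some approximation is needed in the first theorem, since exact labels must have length exponential in $f$ (Remark~\ref{rem:exact}). We do not know whether our factor is optimal, and we have not tried to optimize the label length. The second theorem falls short of polylogarithmic update \emph{time}, which is the main open question about dynamic hierarchies. It shows that the tree itself can be kept stable, so what remains is to find the changes quickly.

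\section{Technical Overview}

\paragraph{Flow labels.}
A failed edge of large capacity may have carried flow for very many light edges. We therefore cannot list in its label everything that its failure affects. Our decoder instead works with a contraction of $G-F$ to $\tO(f)$ vertices.

We sample a spanning tree of low expected congestion~\cite{Rac08,AF09} before $F$ is known. A query breaks the tree into $\tO(f)$ pieces, and each piece is contracted. The rule for breaking a tree path at its least loaded edge is from Madry's $j$-trees~\cite{Mad10}, which were used under updates in~\cite{CGHPS20}. Its useful feature is that the cost of rounding a cut to the pieces involves only the \emph{surviving} tree edges of that cut. The expected cost is thus proportional to the capacity of the cut in $G-F$, however large its capacity was in $G$.

Two obstacles remain. First, the breaking points depend on the whole query, while each label is written in advance. We restrict them to the canonical paths of a top tree~\cite{AHLT05}, so that each label is responsible for only $O(\log n)$ of them. Second, the contracted graph may have about $f^2$ edges, which is more than the labels can describe. We recover a cut sparsifier of it from linear sketches~\cite{AGM12a,AGM12b} stored at the breaking points. Storing sketches of subtrees is the device used for connectivity in~\cite{KKM13,DP21}.

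\paragraph{Low-recourse trees.}
A hierarchy is a good flow sparsifier if, within each cluster, the edges leaving the children can exchange flow with low congestion~\cite{Rac02}. If this fails, then the cluster has a sparse cut. Let $A$ be the side with fewer vertices. Either $A$ contains many edges between children, and we turn $A$ into a single child, or many edges from $A$ leave the cluster, and we split $A$ off. Moves of these two kinds appear in the static constructions of~\cite{BKR03,HHR03}, which work from the top down and finish each level before starting the next.

We apply the moves at all levels to an existing tree, and never rebuild a subtree. Both moves decrease the potential
\[
\sum_{\text{clusters }S}\delta(S)\cdot(\lceil\log n\rceil+\log|S|),
\]
where $\delta(S)$ is the number of edges leaving $S$. An update raises the potential by only $O(\log^2n)$. Since one account pays for every level, nothing is multiplied from level to level. Korhonen's dynamic treewidth algorithm~\cite{Kor25} also pays for restructuring a well-linked decomposition with a logarithmic potential.

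The difficulty is that $A$ may cut through many lower clusters, each with many children. Before making a move, we test whether the same cut is also sparse in a lower cluster. If it is, we make the move there instead. If it is not, then every lower cluster meets one side of the cut in few children, and the drop in potential pays for moving them.

\section{Organization of the Paper}
Section~\ref{sec:prelim} fixes notation and states the known results that we use. Section~\ref{sec:labels} constructs the labels. Sections~\ref{sec:sufficient} and~\ref{sec:dynamic}, which do not depend on Section~\ref{sec:labels}, give the dynamic tree. Appendix~\ref{sec:omitted} proves a variant of a standard sampling lemma.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Conventions.} Logarithms are in base $2$, and $\tO(\cdot)$ hides factors polylogarithmic in $n$. We write $[k]=\{1,\ldots,k\}$ and use $\triangle$ for symmetric difference. \emph{With high probability} means with probability at least $1-n^{-c}$, for any constant $c$ chosen in advance.

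\paragraph{Graphs.} A graph $G=(V,E,\bc)$ is undirected, has $n\ge4$ vertices, and may have parallel edges. Capacities are positive integers. Both they and $|E|$ are polynomially bounded in $n$. For $X\subseteq V$, let $\partial_GX$ be the set of edges leaving $X$ and let $\delta_G(X)$ be their total capacity. Since $\partial(X\triangle Y)=\partial X\triangle\partial Y$, we have
\begin{equation}\label{eq:triangle}
\delta_G(X\triangle Y)\le\delta_G(X)+\delta_G(Y).
\end{equation}
For disjoint $A,B\subseteq V$, the max flow value from $A$ to $B$ is $\lambda_G(A,B)=\min\{\delta_G(X):A\subseteq X\subseteq V\setminus B\}$. A cut within a factor $2$ of this minimum can be found in near-linear time with high probability~\cite{Pen16}.

\begin{theorem}[\cite{FHHP19}]\label{thm:fhhp}
Let $H$ be a multigraph with unit capacities and at most $n$ vertices, let $\epsilon\in(0,1)$, and let $C$ be a sufficiently large constant. Keep each edge $e=uv$ independently with probability $p_e\ge\min\{1,C\log^2n/(\epsilon^2\lambda_H(u,v))\}$, and give it capacity $1/p_e$ if kept. With high probability, every cut is preserved up to a factor $1\pm\epsilon$.
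\end{theorem}

\paragraph{Spanning trees.} For a spanning tree $T$ and $e\in T$, let $\load_T(e)$ be the capacity in $G$ of the cut between the two components of $T-e$. For $e\notin T$, let $\load_T(e)=0$. The next theorem is the duality of~\cite{Rac08,AF09} applied to the low-stretch spanning trees of~\cite{AN19}.

\begin{theorem}[\cite{Rac08,AF09,AN19}]\label{thm:trees}
Given a connected graph $G$, we can sample in polynomial time a spanning tree $T$ such that $\E[\load_T(e)]\le\alpha\,\bc(e)$ for every $e\in E$, where $\alpha=O(\log n\log\log n)$.
\end{theorem}

A \emph{block} of $T$ is a connected set of tree edges. Its \emph{boundary vertices} are those incident to tree edges both inside and outside it. Every tree has a \emph{top tree}, computable in polynomial time~\cite{AHLT05}. This is a binary tree of depth $O(\log n)$ whose nodes are blocks with at most two boundary vertices. Its root is all of $T$, its leaves are the single edges, and every other block is partitioned by its two children, as is the root.

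\paragraph{Flow.} A \emph{demand} $D$ assigns a non-negative amount to each unordered pair of vertices. Let $\con_G(D)$ be the least congestion of a multicommodity flow routing $D$ in $G$, or $\infty$ if there is no such flow. A \emph{tree flow sparsifier} of \emph{quality} $q$ is a tree $\mathcal T$ with leaf set $V$ and non-negative capacities such that $\con_{\mathcal T}(D)\le\con_G(D)\le q\cdot\con_{\mathcal T}(D)$ for all $D$. The \emph{product demand} of a vertex weighting $\mu$ assigns $\mu(u)\mu(v)/\mu(V)$ to each pair $\{u,v\}$, and is zero if $\mu=0$.

\begin{theorem}[\cite{LR99}]\label{thm:lr}
Given a graph $H$ on a set $S$ of at most $n$ vertices, a weighting $\mu$, and $\kappa\ge1$, a deterministic polynomial-time algorithm either certifies that the product demand of $\mu$ has congestion $O(\kappa\log n)$ in $H$, or returns $A\subseteq S$ with $\min\{\mu(A),\mu(S\setminus A)\}>\kappa\,\delta_H(A)$.
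\end{theorem}

\section{Flow Labels under Edge Failures}\label{s:l}\label{sec:labels}

In this section we prove the following theorem, which also allows sets of sources and sinks.

\begin{theorem}\label{thm:labels}
A randomized polynomial-time algorithm assigns $O(\log^{10}n)$-bit labels to the vertices and edges of $G=(V,E,\bc)$ with the following property. Fix any $F\subseteq E$ and any disjoint nonempty $A,B\subseteq V$. From the labels of $A\cup B\cup F$ alone, we can compute in $\tO(|A|+|B|+|F|)$ time a value $\tilde\lambda$ that, with high probability, satisfies
\[
\lambda_{G-F}(A,B)\le\tilde\lambda\le O(\log n\log\log n)\cdot\lambda_{G-F}(A,B).
\]
\end{theorem}

The flow value is a sum over the components of $G$, and a label can name its component. We may therefore assume that $G$ is connected. We do not assume this of $G-F$. Until Section~\ref{sec:labelproof}, we work with one tree $T$ from Theorem~\ref{thm:trees} and a fixed top tree of $T$. Root $T$ arbitrarily, identify each vertex with its depth-first number, and fix a tree edge $e_v$ incident to each vertex $v$.

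\subsection{Contracting to Few Pieces}

Given a query, \emph{mark} the edges of $F\cap T$ and the edges $e_v$ for $v\in A\cup B$. A block of the top tree is \emph{open} if it contains a marked edge. The \emph{frontier} consists of the marked leaves, together with the blocks that are not open but have an open parent. The frontier blocks partition the edges of $T$, and there are $O((|A|+|B|+|F|)\log n)$ of them.

Call a vertex a \emph{key} if it is an endpoint of a marked edge or a boundary vertex of a frontier block. Every vertex of $A\cup B$ is a key, and so is every vertex shared by two frontier blocks. A marked leaf contains exactly two keys. In any other frontier block, each key is incident to a tree edge outside the block. The keys of such a block are therefore exactly its boundary vertices, of which there are one or two.

For a frontier block with two keys, its \emph{bottleneck} is an edge of minimum load on the tree path between them, with ties broken by a fixed order. The bottleneck depends only on the block, and not on the query. Let $R$ be the set of bottlenecks of frontier blocks. Note that $R$ contains all marked edges. The \emph{pieces} are the vertex sets of the components of $T-R$.

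\begin{observation}\label{obs:key}
Each piece contains exactly one key.
\end{observation}
\begin{proof}
Removing $R$ divides each frontier block into subtrees that contain one key each. Subtrees from different blocks meet only at keys. Hence a piece is the union of the subtrees that contain a given key.
\end{proof}

For $e\in T\setminus R$, let $D_e$ be the set of vertices in the piece of $e$ that $e$ separates from the key of that piece.

\begin{lemma}\label{lem:De}
For all $e\in T\setminus R$, we have $\delta_G(D_e)\le2\load_T(e)$.
\end{lemma}
\begin{proof}
Let $Z$ be the frontier block containing $e$. The set $D_e$ consists of vertices of $Z$ that are not keys, so every tree edge incident to it lies in $Z$. The only tree edges leaving $D_e$ are thus $e$ and possibly the bottleneck $b$ of $Z$.

Suppose $b$ leaves $D_e$. Both endpoints of $b$ lie on the path between the two keys of $Z$, and $e$ separates one of these endpoints from its key. So $e$ also lies on that path, and $\load_T(b)\le\load_T(e)$.

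Finally, the tree path of any edge in $\partial_GD_e$ uses a tree edge leaving $D_e$, so the edge is counted in the load of that tree edge.
\end{proof}

Let $H$ be the graph obtained from $G-F$ by contracting each piece to its key. Every cut of $H$ is a cut of $G-F$, so $\lambda_H(A,B)\ge\lambda_{G-F}(A,B)$. The reverse holds up to a factor $O(\alpha)$ in expectation.

\begin{lemma}\label{lem:round}
$\E[\lambda_H(A,B)]\le(1+2\alpha)\,\lambda_{G-F}(A,B)$.
\end{lemma}
\begin{proof}
Fix a set $X$ attaining $\lambda_{G-F}(A,B)$, independently of $T$. Let $X'$ be the union of the pieces whose keys lie in $X$. It defines a cut of $H$ that separates $A$ from $B$.

A vertex lies in $X\triangle X'$ exactly when the tree path from it to its key contains an odd number of edges of $\partial X$. Hence $X\triangle X'$ is the symmetric difference of the sets $D_e$ over $e\in(T\setminus R)\cap\partial X$. None of these edges has failed, because $F\cap T\subseteq R$. By~\eqref{eq:triangle} and Lemma~\ref{lem:De},
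\[
\delta_{G-F}(X')\le\delta_{G-F}(X)+2\sum_{e\in\partial_GX\setminus F}\load_T(e).
\]
The range of the sum does not depend on $T$. By Theorem~\ref{thm:trees}, the expectation of the sum is at most $\alpha\,\delta_{G-F}(X)$.
\end{proof}

\subsection{Sparsifying the Contracted Graph}

Replace each edge $e$ by $\bc(e)$ unit \emph{copies}, oriented from the smaller endpoint to the larger. Give each copy a distinct index in $[N]$, where $N$ is polynomial in $n$, so that the index determines both endpoints. For $Y\subseteq V$, define $\bx_Y\in\{-1,0,1\}^N$ to be $+1$ on copies with only their tail in $Y$, $-1$ on copies with only their head in $Y$, and $0$ elsewhere. Then $\bx_Y=\sum_{v\in Y}\bx_{\{v\}}$ and $\bx_V=0$. Let $\bx^F_Y$ be $\bx_Y$ with the copies of failed edges set to zero.

We call an additive map on $\Z^N$ a \emph{sketch}. Cut sparsifiers were first recovered from sketches by Ahn, Guha, and McGregor~\cite{AGM12b}. We need a decoding time that is near-linear in the number of pieces, so we give a proof. It combines their spanning forest sketch~\cite{AGM12a} with the peeling scheme of~\cite{KX16,ADKKP16}.

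\begin{lemma}\label{lem:sketch}
There is a random sketch $\sk$, with an $O(\log^7n)$-bit public seed, whose values on $\{-1,0,1\}^N$ have $O(\log^8n)$ bits and which has the following property. Fix $F\subseteq E$ and a partition of $V$ into $k$ parts, and let $H$ be the corresponding contraction of $G-F$. Suppose we are given the seed and $\sk(\bx_Y^F)$ for each part $Y$, and can find the part of a vertex in $O(\log n)$ time. Then in $\tO(k)$ time we can compute a graph $\tilde H$ that, with high probability, satisfies $\frac12\delta_H\le\delta_{\tilde H}\le2\delta_H$ on all cuts.
\end{lemma}

The proof uses a support sampler that also reports a tag attached to the sampled index. We construct it in Appendix~\ref{sec:omitted}.

\begin{lemma}\label{lem:sampler}
Suppose each $e\in[N]$ has a non-negative integer tag $\ell(e)=O(\log n)$. There is a random sketch with an $O(\log n)$-bit seed and $O(\log^2n)$-bit values on $\{-1,0,1\}^N$, and a decoder running in $\tO(1)$ time, such that for each fixed $\bx\in\{-1,0,1\}^N$:
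\begin{enumerate}
\item With high probability, the decoder returns either nothing or a pair $(e,\ell(e))$ with $\bx(e)\ne0$.
\item If $\bx\ne0$, it returns a pair with probability at least $1/8$.
\item Whether it returns a pair, and which index it returns, depend only on $\bx$ and the seed.
\end{enumerate}
The sketch of the $e$th unit vector can be computed from $e$, $\ell(e)$, and the seed in $\tO(1)$ time.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:sketch}]
Let $h=\Theta(\log n)$ and $\rho=\Theta(h^2\log^2n)$, with sufficiently large constants. Let $E_0=[N]$, and form $E_{i+1}$ by keeping each element of $E_i$ independently with probability $1/2$. With high probability, $E_h=\emptyset$. Tag each index $e$ with the largest $i\le h$ such that $e\in E_i$. For each $0\le i<h$, take $\rho$ groups of $\Theta(\log n)$ independent samplers, and apply them to the restriction of the input to $E_i$. The sketch $\sk$ consists of these $O(\log^6n)$ samplers, which gives the stated sizes.

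The decoder computes sets of copies $B_0,\ldots,B_{h-1}$ in order. Let $H_i$ be the multigraph on the parts formed by the copies in $E_i\setminus(B_0\cup\dots\cup B_{i-1})$ that have not failed and that join different parts. The set $B_i$ is the union of $\rho$ forests, each a maximal spanning forest of what remains of $H_i$ after the earlier forests are removed.

Each forest is found with its own group of samplers. We know the index and tag of every copy recovered so far, so we can subtract these copies from the samplers of their parts. We then run Bor\r{u}vka's algorithm with a fresh sampler in each round. Summing over the parts of a current component gives the sketch of the edges leaving it. Each component with a leaving edge finds one with probability at least $1/8$. The expected number of such components therefore falls by a factor $15/16$ per round, and $O(\log n)$ rounds suffice with high probability. At most $kh\rho$ copies are recovered in total, so the running time is $\tO(k)$.

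We output $\tilde H=\sum_{i<h}2^iB_i$. For the analysis, define $Z_i=\sum_{j<i}2^jB_j+2^iH_i$, so that $Z_0=H$ and, with high probability, $Z_h=\tilde H$. By the third property of Lemma~\ref{lem:sampler}, the sets $B_0,\ldots,B_i$ are determined by the seeds and $E_0,\ldots,E_i$, as long as no sampler errs. Conditioned on these, $H_{i+1}$ keeps each edge of $H_i-B_i$ independently with probability $1/2$. The endpoints of such an edge are connected in each of the $\rho$ forests, so they have connectivity at least $\rho$ in $H_i$.

Apply Theorem~\ref{thm:fhhp} to $H_i$ with $\epsilon=1/(2h)$, taking $p_e=1$ on $B_i$ and $p_e=1/2$ elsewhere. It shows that $B_i+2H_{i+1}$ preserves the cuts of $H_i$ up to $1\pm\epsilon$. Hence $Z_{i+1}$ preserves the cuts of $Z_i$ up to the same factor. The lemma follows since $(1-\epsilon)^h\ge1/2$ and $(1+\epsilon)^h\le2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:labels}}\label{sec:labelproof}

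\paragraph{The labels.}
Sample $T$, and then sample $\sk$ with fresh randomness. For $e\in T$, let $V_e$ be the set of vertices below $e$, which is an interval of depth-first numbers. The \emph{record} of $e$ consists of this interval and $\sk(\bx_{V_e})$. The \emph{trail} of $e$ consists of:
\begin{itemize}
\item the record of $e$;
\item the path from the root of the top tree to the leaf $e$, written as a bit string;
\item for each sibling of a block on this path that has two boundary vertices, the record of the minimum-load edge between those two vertices.
\end{itemize}
The label of a vertex $v$ contains its number and the trail of $e_v$. The label of an edge $e$ contains the numbers of its endpoints, the sketch of the indicator vector of its copies, and the trail of $e$ if $e\in T$. Every label also contains the seed. We repeat the whole construction $\Theta(\log n)$ times independently and concatenate the results. The length is $O(\log n)\cdot O(\log n)\cdot O(\log^8n)=O(\log^{10}n)$.

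\paragraph{The decoder.}
In each repetition, we are given the trails of all marked edges. Merging their bit strings identifies the frontier. Each frontier block is a marked leaf or a sibling of an open block, so the trails contain the record of every edge of $R$.

The intervals $V_e$ for $e\in R$, together with $V$, form a laminar family. Each piece is a member of this family minus the maximal members strictly inside it. After sorting the intervals, we can locate the piece of any vertex by binary search. By additivity, we obtain $\sk(\bx_Y)$ for all pieces $Y$ using $O(|R|)$ operations on sketches. For each $e\in F$, we then subtract its sketch from the piece of its tail and add it to the piece of its head. This gives $\sk(\bx_Y^F)$ for all $Y$.

The pieces do not depend on the randomness of $\sk$, so Lemma~\ref{lem:sketch} applies and yields $\tilde H$. We compute a $2$-approximate minimum cut in $\tilde H$ between the pieces of $A$ and the pieces of $B$. Let $y$ be its value. We return the minimum of $2y$ over all repetitions. The total time is $\tO(|A|+|B|+|F|)$.

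\paragraph{Correctness.}
With high probability, every repetition satisfies $\lambda_H(A,B)\le2y\le8\lambda_H(A,B)$. Hence $\tilde\lambda\ge\lambda_{G-F}(A,B)$. By Lemma~\ref{lem:round} and Markov's inequality, each repetition has $\lambda_H(A,B)\le2(1+2\alpha)\lambda_{G-F}(A,B)$ with probability at least $1/2$. With high probability this holds in some repetition, and then $\tilde\lambda\le16(1+2\alpha)\lambda_{G-F}(A,B)$. \qed

\medskip
The decoder also finds a cut of $G-F$ with capacity at most $\tilde\lambda$, given as a union of $\tO(|A|+|B|+|F|)$ intervals. The side of any further vertex can be read from its label in $O(\log n)$ time.

\begin{remark}\label{rem:exact}
Exact labels cannot be short. Take a network with $k$ terminals, and join two new vertices $s$ and $t$ to every terminal by edges of very large capacity. Failing one of the two new edges at each terminal selects an arbitrary bipartition of the terminals. So $2k+2$ exact labels would determine the minimum cut for every bipartition. Krauthgamer and Rika~\cite{KR13} show that storing these values takes $2^{\Omega(k)}$ space, on networks with $2^{O(k)}$ vertices.
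\end{remark}

\section{Hierarchies that Give Tree Flow Sparsifiers}\label{sec:sufficient}

From now on, all capacities are $1$. Set $L=\lceil\log n\rceil\ge2$.

\begin{definition}
A \emph{hierarchy} is a sequence of partitions $\calP_0,\ldots,\calP_{L+1}$ of $V$, each refining the next, such that:
\begin{enumerate}
\item $\calP_{L+1}=\{V\}$.
\item For $j\le L$, each $S\in\calP_j$ has $|S|\le2^j$ and lies within one connected component of $G$.
\end{enumerate}
\end{definition}

In particular, $\calP_0$ is the partition into singletons. The members of $\calP_j$ are the \emph{clusters at level $j$}. Equal sets at different levels count as different clusters. The clusters form a tree $\mathcal T$ whose root is the cluster at level $L+1$. We give the edge from a cluster $S$ to its parent the capacity $\delta(S)=\delta_G(S)$.

For a cluster $S$ at level at least $1$ and $v\in S$, let $\mu_S(v)$ be the number of edges at $v$ that leave the child of $S$ containing $v$. The following sufficient condition is due to R\"acke~\cite{Rac02}. We include the short proof for our version of the definitions.

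\begin{lemma}\label{lem:quality}
Suppose that no edge joins two children of the root. Suppose also that, for every cluster $S$ at a level in $[L]$, the product demand of $\mu_S$ has congestion at most $\gamma$ in $G[S]$. Then $\mathcal T$ is a tree flow sparsifier of quality $4\gamma L$.
\end{lemma}
\begin{proof}
Each tree edge corresponds to a cut of $G$ with the same capacity, so $\con_{\mathcal T}\le\con_G$. For the other direction, let $D$ satisfy $\con_{\mathcal T}(D)\le1$. Then the total demand separated by a non-root cluster $S$ is at most $\delta(S)$. In particular, no demand is separated by a child of the root.

For a cluster $S$ with $\delta(S)>0$, let $b_S$ be the distribution of the endpoint in $S$ of a uniformly random edge of $\partial S$. When $\mu_S\ne0$, let $m_S=\mu_S/\mu_S(S)$. Consider a pair $\{u,v\}$ with positive demand. Let $\{u\}=S_0,S_1,\ldots,S_j$ be the clusters from $u$ up to the lowest common ancestor of $u$ and $v$. We move the demand from $u$ through the distributions
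\[
b_{S_0},\ m_{S_1},\ b_{S_1},\ m_{S_2},\ \ldots,\ b_{S_{j-1}},\ m_{S_j},
\]
using the product coupling in each step. The first distribution is the point mass at $u$. We do the same from $v$, and join the two flows at $m_{S_j}$.

Assign to each cluster $S$ the steps that involve $m_S$. At most $\delta(C)$ units move between $b_C$ and $m_S$ for each child $C$, and at most $\delta(S)$ units move between $b_S$ and $m_S$. We have $\sum_C\delta(C)b_C=\mu_S$ and $\delta(S)b_S\le\mu_S$. Hence each unordered pair $\{w,z\}\subseteq S$ exchanges at most $4\mu_S(w)\mu_S(z)/\mu_S(S)$ units. This can be routed in $G[S]$ with congestion $4\gamma$. Clusters at one level are disjoint, so summing over the $L$ levels gives the result.
\end{proof}

\section{Maintaining the Hierarchy}\label{sec:dynamic}

We store $\mathcal T$ by parent pointers and capacities, with the leaves permanently identified with $V$. A \emph{change} creates a node, deletes a node, or resets the parent or the capacity of one node.

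\begin{theorem}\label{thm:dynamic}
Let $G$ be an unweighted graph on $n$ vertices that starts with no edges and undergoes edge insertions and deletions. A deterministic algorithm, using polynomial time per update, maintains a tree flow sparsifier of $G$ with quality $O(\log^4n)$ and depth $\lceil\log n\rceil+1$. For every $t$, the first $t$ updates cause $O(t\log^3n)$ changes.
\end{theorem}

Set $\Lambda=4L(L+1)$, and define the potential
\[
\Phi=\sum_{j=0}^{L}\sum_{S\in\calP_j}\delta(S)\,(L+\log|S|).
\]
Each \emph{weight} $L+\log|S|$ lies in $[L,2L]$. An edge leaves at most two clusters per level, so it contributes at most $\Lambda$ to $\Phi$.

\subsection{Local Moves}

For a cluster $S$ at level at least $1$ and $A\subseteq S$, we count three kinds of edges:
\begin{itemize}
\item $\cut_S(A)$ is the number of edges between $A$ and $S\setminus A$.
\item $\out_S(A)$ is the number of edges between $A$ and $V\setminus S$.
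\item $\inn_S(A)$ is the number of edges with both endpoints in $A$ that join different children of $S$.
\end{itemize}
Every edge counted by $\mu_S(A)$ is of one of these kinds, so
\begin{equation}\label{eq:mu}
\mu_S(A)\le2\inn_S(A)+\out_S(A)+\cut_S(A).
\end{equation}

\begin{definition}
Let $S$ be a cluster at level $j\ge1$, and let $A\subseteq S$ lie within one component of $G$. The pair $(S,A)$ is a \emph{merge violation} if
\[
|A|\le2^{j-1}\quad\text{and}\quad\inn_S(A)>\out_S(A)+\Lambda\cut_S(A).
\]
It is a \emph{split violation} if it is not a merge violation, and
\[
|A|\le|S|/2\quad\text{and}\quad\out_S(A)>2\Lambda\cut_S(A).
\]
\end{definition}

The root has no split violations, since no edge leaves it. We begin with two observations.

\begin{observation}\label{obs:noviol}
Let $S$ be a cluster at a level $j\in[L]$, and let $A\subseteq S$ have $|A|\le|S|/2$. If $(S,A)$ is not a violation, then $\mu_S(A)\le9\Lambda\cut_S(A)$.
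\end{observation}
\begin{proof}
Both size conditions hold, because $|S|\le2^j$. Hence $\out_S(A)\le2\Lambda\cut_S(A)$ and $\inn_S(A)\le3\Lambda\cut_S(A)$. Now apply~\eqref{eq:mu}.
\end{proof}

\begin{observation}\label{obs:children}
Let $S$ be a cluster at a level in $[L]$, and let $A\subseteq S$ be a proper subset of a component of $G$. Then at most $\mu_S(A)+\cut_S(A)$ children of $S$ meet $A$.
\end{observation}
\begin{proof}
Suppose a child $C$ meets $A$. Then $C\cap A$ is a nonempty proper subset of a component, so some edge leaves it. If this edge leaves $C$, then its endpoint in $C\cap A$ contributes to $\mu_S(A)$. Otherwise it joins $C\cap A$ to $C\setminus A$ and contributes to $\cut_S(A)$. Different children make different contributions.
\end{proof}

To \emph{cut below $S$ along $A$}, we take every proper descendant $C$ of $S$ that meets both $A$ and $S\setminus A$, and replace it by the two clusters $C\cap A$ and $C\setminus A$. The result is again a hierarchy. We say that $A$ is \emph{clean below $S$} if there is no proper descendant $C$ of $S$ for which $(C,C\cap A)$ or $(C,C\setminus A)$ is a violation. This can be tested in polynomial time. In the next three lemmas, all edge counts refer to the hierarchy before it is modified.

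\begin{lemma}\label{lem:cut}
Suppose $A$ is clean below $S$, and let $x=\cut_S(A)$. Cutting below $S$ along $A$ takes $O(\Lambda Lx)$ changes, and raises the contribution of each lower level to $\Phi$ by at most $4Lx$.
\end{lemma}
\begin{proof}
The descendants $C$ at one level satisfy $\sum_C\cut_C(C\cap A)\le x$. The total boundary of that level therefore grows by at most $2x$. No weight increases, and all weights are at most $2L$. This proves the bound on $\Phi$.

Consider a descendant $C$ that is cut, and let $B$ be its side with fewer vertices, breaking a tie arbitrarily. We keep the node of $C$ for $C\setminus B$ and create a node for $B$. Children of $C$ that do not meet $B$ keep their parent. The number of changes at $C$ is thus proportional to the number of children meeting $B$, which is at least one. By cleanness, $(C,B)$ is not a violation. Observations~\ref{obs:noviol} and~\ref{obs:children} then bound this number of children by $10\Lambda\cut_C(B)$. Summing over all $C$ gives $O(\Lambda Lx)$.
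\end{proof}

Given a split violation $(S,A)$, the \emph{split move} cuts below $S$ along $A$, and then replaces $S$ by $A$ and $S\setminus A$.

\begin{lemma}\label{lem:split}
Suppose $(S,A)$ is a split violation and $A$ is clean below $S$. The split move decreases $\Phi$ by at least $\out_S(A)/2$ and takes $O(L\out_S(A))$ changes.
\end{lemma}
\begin{proof}
Let $x=\cut_S(A)$. At the level of $S$, the new boundary adds at most $4Lx$ to $\Phi$. At the same level, each edge counted by $\out_S(A)$ loses at least $1$ in weight, because $|A|\le|S|/2$. At most $L+1$ levels are affected in all. By Lemma~\ref{lem:cut}, the potential changes by at most
\[
\Lambda x-\out_S(A)\le-\out_S(A)/2.
\]

After cutting, we create a node for $A$ and move the children inside $A$ to it. Since $(S,A)$ is not a merge violation, $\inn_S(A)\le\out_S(A)+\Lambda x\le2\out_S(A)$. By Observation~\ref{obs:children} and~\eqref{eq:mu}, we move $O(\out_S(A))$ children. The cutting itself takes $O(\Lambda Lx)=O(L\out_S(A))$ changes.
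\end{proof}

Given a merge violation $(S,A)$, the \emph{merge move} cuts below $S$ along $A$, and then replaces all children of $S$ inside $A$ by the single child $A$. The definition of a merge violation ensures that the result is a hierarchy.

\begin{lemma}\label{lem:merge}
Suppose $(S,A)$ is a merge violation and $A$ is clean below $S$. The merge move decreases $\Phi$ by at least $L\inn_S(A)$ and takes $O(L\inn_S(A))$ changes.
\end{lemma}
\begin{proof}
Let $j$ be the level of $S$ and let $x=\cut_S(A)$. Since $\inn_S(A)\ge1$, we have $|A|\ge2$ and $j\ge2$.

Cutting raises $\Phi$ by at most $\Lambda x$. The merge then affects only level $j-1$. Each edge counted by $\inn_S(A)$ leaves two boundaries there, which saves at least $2L$. Each of the $\out_S(A)+x$ edges leaving $A$ gains at most $L$ in weight. The total change is at most
\[
\Lambda x+L(\out_S(A)+x)-2L\inn_S(A)\le L(\out_S(A)+\Lambda x)-2L\inn_S(A)\le-L\inn_S(A).
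\]
The first inequality uses $\Lambda+L\le L\Lambda$, and the second uses the violation.

Cutting takes $O(\Lambda Lx)=O(L\inn_S(A))$ changes. It remains to count the grandchildren of $S$ that receive a new parent in the merge. Let $C_1,\ldots,C_r$ be the original children that meet $A$, where $r\ge2$. Let $B_i=C_i\cap A$, ordered so that $B_1$ is largest. We use the node of $B_1$ for $A$. For each $i\ge2$, we move the children of $B_i$ to this node and delete the node of $B_i$.

For $i\ge2$ we have $|B_i|\le|A|/2\le2^{j-2}$. By cleanness, $(C_i,B_i)$ is not a merge violation, so
\[
\inn_{C_i}(B_i)\le\out_{C_i}(B_i)+\Lambda\cut_{C_i}(B_i).
\]
The children of $B_i$ correspond to the original children of $C_i$ that meet $B_i$. Also, $B_i\subsetneq A$, so $B_i$ is a proper subset of a component. By Observation~\ref{obs:children} and~\eqref{eq:mu}, there are at most $3\out_{C_i}(B_i)+3\Lambda\cut_{C_i}(B_i)$ such children. Finally,
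\[
\sum_i\out_{C_i}(B_i)=\mu_S(A)\le3\inn_S(A)\qquad\text{and}\qquad\Lambda\sum_i\cut_{C_i}(B_i)\le\Lambda x\le\inn_S(A).
\]
So the merge itself takes $O(\inn_S(A))$ changes.
\end{proof}

We can now remove the assumption of cleanness.

\begin{corollary}\label{cor:improve}
Given any violation, we can make a move in polynomial time that decreases $\Phi$ by some amount $g\ge1/2$ and takes $O(Lg)$ changes.
\end{corollary}
\begin{proof}
Let $(S,A)$ be the violation. While $A$ is not clean below $S$, replace $(S,A)$ by a violation in a proper descendant that witnesses this. The level drops each time, so the loop ends. Then apply Lemma~\ref{lem:split} or Lemma~\ref{lem:merge}.
\end{proof}

We write $\textsc{Improve}(S,A)$ for this procedure.

\subsection{Proof of Theorem~\ref{thm:dynamic}}

Initially, $\calP_0,\ldots,\calP_L$ are all the partition into singletons, and $\Phi=0$. We handle each update in two steps.

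\paragraph{Applying the update.}
If the update is an insertion, or deletes an edge that is not a bridge, we apply it and correct the $O(L)$ affected capacities. No component is split, so we still have a hierarchy. The potential rises by at most $\Lambda$.

Suppose instead that the update deletes a bridge $e$. Let $A$ be one of the two components that the deletion will create. For the moment, we leave $e$ in the graph. While $A$ is not clean below the root, we call \textsc{Improve} on a violation that witnesses this. We then cut below the root along $A$. Only $e$ leaves $A$, so by Lemma~\ref{lem:cut} this takes $O(\Lambda L)$ changes and raises $\Phi$ by at most $\Lambda$. Each non-root cluster now lies within a component of $G-e$. We delete $e$ and correct the $O(L)$ affected capacities, which does not raise $\Phi$.

\paragraph{Restoring the quality.}
We repeat the following until neither case applies.
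\begin{enumerate}
\item Suppose an edge joins two children of the root. Let $A$ be the component of $G$ containing this edge. At the root, $\cut_V(A)=\out_V(A)=0$, $\inn_V(A)\ge1$, and $|A|\le2^L$. So $(V,A)$ is a merge violation, and we call $\textsc{Improve}(V,A)$.
\item Otherwise, run Theorem~\ref{thm:lr} on $G[S]$ and $\mu_S$ with $\kappa=9\Lambda$, for each cluster $S$ at a level in $[L]$. Suppose one of these calls returns a cut, and let $A$ be a side with $|A|\le|S|/2$. Then $\mu_S(A)>9\Lambda\cut_S(A)$, so $(S,A)$ is a violation by Observation~\ref{obs:noviol}. We call $\textsc{Improve}(S,A)$.
\end{enumerate}

\paragraph{Analysis.}
We always have $0\le\Phi\le\Lambda|E|$, and each call to \textsc{Improve} lowers $\Phi$ by at least $1/2$. Both loops therefore end in polynomial time. When the second loop ends, Lemma~\ref{lem:quality} applies with $\gamma=O(\Lambda\log n)$. The quality is $O(L\Lambda\log n)=O(\log^4n)$.

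Outside the calls to \textsc{Improve}, an update takes $O(\Lambda L)$ changes and raises $\Phi$ by at most $\Lambda$. Over the first $t$ updates, the calls therefore lower $\Phi$ by at most $\Lambda t$ in total. By Corollary~\ref{cor:improve}, they take $O(L\Lambda t)$ changes. The total is $O(t\log^3n)$. \qed

\medskip
One consequence of low recourse is that the flow values in all versions of a graph can be stored in near-linear space.

\begin{corollary}
Given a sequence of $t\le\operatorname{poly}(n)$ updates to an initially empty unweighted graph, we can build in polynomial time a data structure of $O(n\log n+t\log^3n)$ words with the following property. For any $u\ne v$ and $i\le t$, it returns in $O(\log^2n)$ time an $O(\log^4n)$-approximation of the $u$-$v$ max flow after update $i$.
\end{corollary}
\begin{proof}
Run the algorithm of Theorem~\ref{thm:dynamic}, and store at each node the list of its parents and capacities, sorted by time. Using one binary search per level, we walk up from $u$ and from $v$ in the $i$th tree. We return the smallest capacity on the path between them.
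\end{proof}

\appendix

\section{Omitted Proofs}\label{sec:omitted}

\subsection{Proof of Lemma~\ref{lem:sampler}}

The construction is the usual support sampler, as used in~\cite{AGM12a}, with one extra counter for the tag.

\begin{proof}
Let $w=\lceil\log N\rceil+2$, and let $p$ be a prime that exceeds $N$ by a sufficiently large polynomial factor. The seed consists of a pairwise independent function $g:[N]\to[2^w]$ with uniform values, and an independent uniform $z\in\Z_p$. For $0\le a\le w$, let $I_a=\{e:g(e)\le2^{w-a}\}$, and store
\[
\sigma_1=\sum_{e\in I_a}\bx(e)\,e,\qquad
\sigma_2=\sum_{e\in I_a}\bx(e)\,z^e\bmod p,\qquad
\sigma_3=\sum_{e\in I_a}\bx(e)\,\ell(e).
\]
This map is additive, has the stated size, and can be evaluated on a unit vector as required. The decoder \emph{accepts} $a$ if $1\le|\sigma_1|\le N$ and $\sigma_2\equiv\operatorname{sign}(\sigma_1)z^{|\sigma_1|}\pmod p$. It returns $(|\sigma_1|,|\sigma_3|)$ for the first accepted $a$, if there is one. Only $\sigma_3$ involves the tags, which gives (3).

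If $I_a$ contains exactly one index in the support of $\bx$, then $a$ is accepted and its pair is correct. Otherwise, suppose $1\le|\sigma_1|\le N$. Then
\[
\sum_{e\in I_a}\bx(e)Z^e-\operatorname{sign}(\sigma_1)Z^{|\sigma_1|}
\]
is a nonzero polynomial over $\Z_p$ of degree at most $N$, and it does not depend on $z$. So $a$ is accepted with probability at most $N/p$. A union bound over $a$ gives (1).

For (2), let $s\ge1$ be the size of the support. Choose $a$ such that $q=2^{-a}$ satisfies $1/4\le sq\le1/2$. By pairwise independence, $I_a$ contains exactly one index in the support with probability at least $sq-s(s-1)q^2\ge sq(1-sq)\ge1/8$.
\end{proof}

\end{document}
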